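\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbf M}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\numberwithin{equation}{section}

\begin{document}

\title[Volume of balls and essential manifolds]{Volume of balls in the universal cover of essential manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

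\begin{abstract}
We show that the universal cover of a closed essential Riemannian $n$-manifold with torsion-free fundamental group contains, for every $R>0$, a ball of radius~$R$ and volume at least~$c_nR^n$. This was known for rationally essential manifolds. When the group has torsion, the bound persists up to the least diameter of an orbit of a nontrivial subgroup. The proof rests on an equivariant isoperimetric inequality whose constants do not depend on the group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Consider a connected closed Riemannian manifold~$(M,g)$ of dimension~$n$, with universal cover~$\tilde M$. For $R>0$, set
\begin{equation}
V(\tilde M,R) = \max_{x \in \tilde M} \vol B(x,R),
\end{equation}
where $B(x,R)$ is the closed ball of radius~$R$ around~$x$. An upper bound on $V(\tilde M,R)/R^n$ by a small constant is the analogue at scale~$R$ of positive scalar curvature. This point of view is explained in~\cite{guth10}. We are concerned with the topological conditions which rule out such a bound.

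The manifold~$M$ is called essential if its fundamental class has nonzero image in the homology of~$\pi_1(M)$. The coefficients are~$\Z$ in the orientable case and~$\Z_2$ in the nonorientable case. An orientable manifold is called rationally essential if this image has infinite order.

M.~Gromov proved in~\cite{gro83} that the systole of an essential manifold, that is, the least length of a noncontractible loop, is at most $C_n \vol(M,g)^{1/n}$. L.~Guth localized this inequality and obtained the first two cases of the next theorem. The third case is due to S.~Braun and R.~Sauer.

\begin{theorem}[\cite{guth11}, \cite{b-s}] \label{theo:known}
There is a constant $c_n>0$ such that the inequality
\begin{equation} \label{eq:main}
V(\tilde M,R) \geq c_n R^n
\end{equation}
holds in each of the following cases:
\begin{enumerate}
\item $M$ is essential and $R \leq \frac12 \sys(M,g)$;
\item $M$ is aspherical and $R$ is arbitrary;
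\item $M$ is rationally essential and $R$ is arbitrary.
\end{enumerate}
\end{theorem}

Real projective spaces show that~\eqref{eq:main} cannot hold at all scales for all essential manifolds. Their fundamental group has torsion, and the question left by Theorem~\ref{theo:known} is whether torsion is the only obstruction. This is the macroscopic form of a conjecture of M.~Gromov, according to which a closed manifold with positive scalar curvature and torsion-free fundamental group is inessential (see~\cite{gro96} and~\cite{b-d} for stronger formulations). \\

Our first result answers this question.

\begin{theorem} \label{theo:tf}
There is a constant $c_n>0$ with the following property. If $(M,g)$ is a closed essential Riemannian $n$-manifold with torsion-free fundamental group, then
\[
V(\tilde M,R) \geq c_n R^n \quad \text{for every } R>0.
\]
\end{theorem}

By a theorem of I.~Babenko~\cite{bab}, an orientable inessential manifold carries metrics of arbitrarily small volume in which all loops of length at most~$2$ are contractible. For these metrics, $V(\tilde M,1)$ is arbitrarily small. Theorem~\ref{theo:tf} therefore yields a characterization.

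\begin{corollary}
A closed orientable manifold with torsion-free fundamental group satisfies $\inf_g V(\tilde M,1)>0$ if and only if it is essential.
\end{corollary}

Theorem~\ref{theo:tf} also gives a counting version of the systolic inequality. The case $k=1$ is M.~Gromov's theorem, and flat tori show that the dependence on~$k$ is optimal.

\begin{corollary} \label{cor:loops}
Let $(M,g)$ be as in Theorem~\ref{theo:tf}. For every integer $k \geq 1$, some point of~$M$ is the basepoint of $k$ noncontractible and pairwise nonhomotopic loops of length at most $C_n \big(k \vol(M,g)\big)^{1/n}$.
\end{corollary}

Our second result makes no assumption on the fundamental group. It involves the invariant
\begin{equation}
\tau(M,g) = \inf \big\{ \diam (\langle \gamma \rangle x) \mid x \in \tilde M, \ \gamma \in \pi_1(M), \ \gamma \neq 1 \big\},
\end{equation}
where $\langle \gamma \rangle x$ is the orbit of~$x$ under the cyclic group generated by~$\gamma$. We have $\tau(M,g) \geq \sys(M,g)$, and $\tau(M,g)$ is infinite exactly when $\pi_1(M)$ is torsion-free. Hence the following statement contains both Theorem~\ref{theo:tf} and the first case of Theorem~\ref{theo:known}.

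\begin{theorem} \label{theo:tau}
There is a constant $c_n>0$ such that every closed essential Riemannian $n$-manifold satisfies
\[
V(\tilde M,R) \geq c_n R^n \quad \text{for every positive real number } R \leq \tau(M,g).
\]
\end{theorem}

This theorem has content even when the fundamental group is finite.

\begin{corollary} \label{cor:sphere}
Let $p$ be a prime and $n \geq 2$. Every free isometric action of~$\Z_p$ on a Riemannian sphere $(S^n,g)$ has an orbit of diameter at most $C_n \vol(S^n,g)^{1/n}$, where $C_n$ does not depend on~$p$.
\end{corollary}

The systolic inequality of the quotient gives this bound only with an extra factor~$p^{1-1/n}$.

Theorems~\ref{theo:tf} and~\ref{theo:tau} are deduced from Theorem~\ref{theo:rips}, which applies to arbitrary regular coverings and also recovers the third case of Theorem~\ref{theo:known}. We make no attempt to optimize the constants. \\

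The difficulty is the following. One would like to cut out of~$\tilde M$ a ball of small volume together with all its translates. Above the systole, these translates overlap with no bound on the multiplicity. In~\cite{b-s}, they are separated by means of an action on a Cantor set and the outcome is averaged, so that torsion classes are lost.

We keep integral coefficients throughout. The scheme is the cut-and-fill induction of M.~Gromov~\cite{gro83}, in the form given to it by S.~Wenger~\cite{wen}. The step which breaks down equivariantly is the cone inequality, since a cycle spread along an orbit has no natural apex. To replace it, we send the cycle into~$\ell^2(\Gamma)$, where $\Gamma$ is the deck group, and fill it by a chain which is almost minimal among invariant chains. The first variation of volume is linear in the vector field. Therefore this chain obeys the monotonicity formula in~$\ell^2(\Gamma)$ itself, however much the translates overlap, and it has to stay close to its boundary.

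Equivariant maps into Hilbert spaces were used by G.~Besson, G.~Courtois and S.~Gallot~\cite{bcg} to define the spherical volume, and A.~Song~\cite{song} studied currents in the corresponding quotients. The passage from invariant to arbitrary variations is an instance of symmetric criticality~\cite{pal}. The use of Ekeland's principle to control the support of a filling comes from~\cite{a-k} and~\cite{wen}. \\

Several neighboring results should be mentioned. If all the balls of a given radius in a complete manifold have small volume, then its Urysohn width of codimension one is small (see~\cite{guth17}, \cite{llnr}, \cite{pap} and~\cite{nab}). Applied to~$\tilde M$, these theorems ignore the deck group, and they do not give~\eqref{eq:main} at all scales for the manifolds of Example~\ref{ex:klein}. Lower bounds on $V(\tilde M,R)$ in terms of the simplicial volume can be found in~\cite{b-s} and~\cite{alp}. Widths of codimension two are discussed in~\cite{abg} and~\cite{k-s}. For the scalar curvature itself, the recent preprint~\cite{oai} proves that positivity forces rational inessentiality. \\

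Here is the plan of the paper. Section~\ref{sec:curr} collects the facts on currents and quotient spaces that we need. The monotonicity formula is obtained in Section~\ref{sec:hilb}, and the substitute for the cone inequality in Section~\ref{sec:orbit}. The equivariant isoperimetric inequality is proved in Section~\ref{sec:iso}. It is applied to coverings of manifolds in Section~\ref{sec:cover}.

\section{Integral currents, quotients and lifted volume} \label{sec:curr}

This section fixes the notation and records some standard facts. \\

We use the metric currents of L.~Ambrosio and B.~Kirchheim~\cite{a-k}. The ambient spaces are complete and separable, and all currents have bounded support. Balls are closed unless stated otherwise. The mass measure of a current~$T$ is denoted by~$\|T\|$ and its total mass by~$\M(T)$. An integral current is an integer rectifiable current whose boundary has finite mass. A cycle is an integral current with zero boundary, and every integral $0$-current counts as a cycle. If $f$ is $b$-Lipschitz on the support of a $k$-current~$T$, then $\M(f_\# T) \leq b^k \M(T)$. We will rely on four further properties.

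\begin{enumerate}
\item[(C1)] The integer rectifiable $k$-currents form a complete metric space for the distance $\M(S-S')$. The mass is lower semicontinuous under weak convergence, and the boundary of an integral current is integral (see~\cite[\S\S3, 4, 8]{a-k}).

\item[(C2)] There is $\kappa_k>0$ such that every integer rectifiable $k$-current~$T$ satisfies
\[
\liminf_{r \to 0} \, r^{-k} \|T\|(B(y,r)) \geq \kappa_k
\]
at $\|T\|$-almost every point~$y$. In a Hilbert space, $\|T\|$ is the $k$-dimensional Hausdorff measure weighted by the multiplicity, and the usual area formula applies (see~\cite[\S\S4, 9]{a-k}).

\item[(C3)] Let $T$ be integral and $\delta$ be a $1$-Lipschitz function. For almost every~$s$, the restriction $T \llcorner \{\delta \leq s\}$ is integral. The slices $T_s = \partial (T \llcorner \{\delta \leq s\}) - (\partial T) \llcorner \{\delta \leq s\}$ satisfy
\[
\int_a^b \M(T_s) \, ds \leq \|T\|(\{a<\delta<b\})
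\]
(see~\cite[\S5]{a-k}).

\item[(C4)] Let $T$ be an integral $k$-current and $h(t,y)=h_t(y)$ be a map on $[0,1] \times \supp T$ which is $a$-Lipschitz in~$t$ and $b$-Lipschitz in~$y$. Then $h_\#([0,1] \times T)$ is integral, its mass is at most $(k+1) a b^k \M(T)$, and its boundary is
\[
h_{1\#}T - h_{0\#}T - h_\#([0,1] \times \partial T)
\]
(see~\cite[\S10]{a-k} and~\cite[\S2]{wen}).
\end{enumerate}

Let $\Gamma$ be a countable group acting by isometries, with closed orbits, on a complete separable metric space~$E$. The action need not be free. The image of $x \in E$ in the quotient is written~$\bar x$. The distance $d(\bar x,\bar y) = \inf_\gamma d(x,\gamma y)$ makes $E/\Gamma$ a complete separable metric space. An equivariant map and the map it induces between the quotients are denoted by the same letter.

\begin{lemma} \label{lem:lip}
Let $f$ be an equivariant map defined on an invariant subset of~$E$. Suppose that $d(f(x),f(y)) \leq b \, d(x,y)$ whenever $d(x,y)<a$, and that the image of the induced map has diameter at most~$\Delta$. Then the induced map is $\max(b,\Delta/a)$-Lipschitz.
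\end{lemma}

\begin{proof}
If $d(\bar x,\bar y)<a$, use lifts which almost realize this distance. Otherwise, use the bound on the diameter.
\end{proof}

A finite Borel measure~$\sigma$ on~$E/\Gamma$ lifts to the invariant measure on~$E$ given by
\begin{equation} \label{eq:lift}
\tilde \sigma(U) = \int_{E/\Gamma} \card \{ \gamma \in \Gamma \mid \gamma y \in U \} \, d\sigma(\bar y).
\end{equation}
For a current~$T$ in~$E/\Gamma$, we write $\mu_T$ for the lift of~$\|T\|$, and we put
\[
V_T(x,r) = \mu_T(B(x,r)), \qquad v_T(x,r) = \|T\|(B(\bar x,r)).
\]
Thus, $V_T$ measures volume upstairs and $v_T$ measures it downstairs. The two are compared by counting orbit points. Set
\[
N(x,x',s) = \card \{ \gamma \in \Gamma \mid d(\gamma x,x') \leq s \}, \qquad N(x,s)=N(x,x,s).
\]
The triangle inequality gives $N(x,x',s) \leq N(x,2s)$. We call the action proper if all these numbers are finite.

\begin{lemma} \label{lem:count}
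Assume that the action is proper. If $\sigma$ has total mass~$m$ and is carried by $B(\bar x,r)$, then
\begin{equation} \label{eq:count}
m \, N(x,x',s-r) \leq \tilde \sigma(B(x',s)) \leq m \, N(x,x',s+r)
\end{equation}
for all $x' \in E$ and $s \geq 0$. In particular, every current~$T$ in $E/\Gamma$ satisfies
\begin{equation} \label{eq:Vv}
V_T(x,r) \leq N(x,2r) \, v_T(x,r), \qquad N(x,s) \, v_T(x,r) \leq V_T(x,r+s).
\end{equation}
\end{lemma}

\begin{proof}
Each point of $B(\bar x,r)$ has a lift~$y$ with $d(x,y) \leq r$. The number of $\gamma$ such that $\gamma y \in B(x',s)$ then lies between $N(x,x',s-r)$ and $N(x,x',s+r)$. Integrating gives~\eqref{eq:count}. For~\eqref{eq:Vv}, take $x'=x$ and let $\sigma$ be the restriction of~$\|T\|$ to $B(\bar x,r)$.
\end{proof}

\section{Almost minimal currents in Hilbert quotients} \label{sec:hilb}

The goal of this section is a lower bound on the lifted volume of a well-chosen filling in a quotient of~$\ell^2(\Gamma)$. \\

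Let $\Gamma$ act on the real Hilbert space~$\ell^2(\Gamma)$ by left translations. For every vector~$y$, the function $\gamma \mapsto \langle \gamma y,y \rangle$ vanishes at infinity. Consequently,
\begin{equation} \label{eq:mix}
\{ \gamma \in \Gamma \mid |\gamma y-y| \leq |y| \} \text{ is finite for every } y \neq 0.
\end{equation}
In particular, the orbits are closed. Fix $b>0$. Denote by~$Q$ the quotient by~$\Gamma$ of the ball $B(0,b) \subset \ell^2(\Gamma)$, and by $q:B(0,b) \longrightarrow Q$ the projection.

\begin{lemma} \label{lem:section}
Every integer rectifiable current~$T$ in~$Q$ can be written as $T=q_\# \hat T$, where $\hat T$ is an integer rectifiable current in~$B(0,b)$ such that $q_\# \|\hat T\| = \|T\|$.
\end{lemma}

\begin{proof}
Let $y \neq 0$. By~\eqref{eq:mix}, its stabilizer~$H$ is finite, and there is $\varepsilon>0$ such that $|\gamma y-y|>4\varepsilon$ for all $\gamma \notin H$. The map~$q$ preserves distances on the closed set of $H$-fixed points of $B(y,\varepsilon) \cap B(0,b)$. The group~$\Gamma$ has countably many finite subgroups and $\ell^2(\Gamma)$ is separable. Hence $B(0,b)$ is covered by~$\{0\}$ and countably many of these sets. Partition~$Q$ into countably many Borel sets, each contained in the image of one of them. Lift the restriction of~$T$ to each part by the corresponding isometry, and let $\hat T$ be the sum of these lifts.
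\end{proof}

\begin{proposition} \label{prop:mono}
Let $T_0$ be an integral $k$-current in~$Q$, with $k \geq 1$. There is an integral $k$-current~$T$ in~$Q$, with $\partial T = \partial T_0$ and $\M(T) \leq \M(T_0)$, such that for $\|T\|$-almost every point~$\bar u$,
\begin{equation} \label{eq:mono}
V_T(u,\eta) \geq 2^{-k} \kappa_k \, e^{-\eta} \eta^k
\end{equation}
whenever $0<\eta \leq \frac14 |u|$, $|u|+2\eta \leq b$ and $\eta< \dist(\bar u, \supp \partial T_0)$.
\end{proposition}

\begin{proof}
Ekeland's principle~\cite{eke} states the following. If $F$ is a lower semicontinuous function from a complete metric space to $[0,+\infty]$ and $F(S_0)$ is finite, then there is a point~$S_1$ with $F(S_1) \leq F(S_0)$ and $F(S_1) \leq F(S)+d(S,S_1)$ for all~$S$.

By~(C1), this applies to $F(S) = \M(T_0+\partial S)$ on the space of integer rectifiable $(k+1)$-currents of~$Q$, with $S_0=0$. The current $T=T_0+\partial S_1$ is integral and has the required boundary and mass. Moreover,
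\begin{equation} \label{eq:eke}
\M(T) \leq \M(T+\partial S) + \M(S)
\end{equation}
for every integral $(k+1)$-current~$S$ in~$Q$. Let $\hat T$ be given by Lemma~\ref{lem:section}.

Take a point~$\bar u$ at which the density bound~(C2) holds, and take $\eta$ as in the statement. Choose a smooth nonincreasing function $\varphi:\R \longrightarrow [0,1]$ equal to~$1$ on $(-\infty,\frac12]$ and to~$0$ on $[1,+\infty)$. For $0<s \leq \eta$, consider the vector field
\[
X(y) = \sum_{\gamma \in \Gamma} \varphi \left( \frac{|y-\gamma u|}{s} \right) (y-\gamma u).
\]
Since $4\eta \leq |u|$, it follows from~\eqref{eq:mix} that the number of terms which do not vanish identically on a given ball of radius~$\eta$ is bounded independently of the ball. Thus, $X$ is smooth, bounded, has bounded derivative, and is equivariant. For small $t>0$, the map $f_t(y) = y - tX(y)$ sends $B(0,b)$ into itself. It induces a Lipschitz map of~$Q$ which fixes $\supp \partial T$ pointwise.

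Let $S_t$ be the image of $[0,t] \times T$ under this homotopy. By~(C4), we have $T+\partial S_t = f_{t\#}T$. The currents $f_{t\#}T$ and~$S_t$ are the images under the $1$-Lipschitz map~$q$ of the corresponding currents built from~$\hat T$. The area formula therefore gives
\begin{align*}
\M(f_{t\#}T) &\leq \M(T) - t \int \Div_{\hat T} X \, d\|\hat T\| + O(t^2), \\
\M(S_t) &\leq t \int |X| \, d\|\hat T\| + O(t^2),
\end{align*}
where $\Div_{\hat T}$ is the divergence along the approximate tangent plane of~$\hat T$. The overlap of the translates affects only the terms~$O(t^2)$. Inserting these bounds in~\eqref{eq:eke} and letting $t$ tend to zero, we get
\begin{equation} \label{eq:var}
\int \Div_{\hat T} X \, d\|\hat T\| \leq \int |X| \, d\|\hat T\|.
\end{equation}

Write $r_\gamma = |y-\gamma u|$. The term of index~$\gamma$ in~$X$ has norm at most $s \, \varphi(r_\gamma/s)$. As $\varphi' \leq 0$, its divergence along any $k$-plane is at least
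\[
k \, \varphi(r_\gamma/s) + \frac{r_\gamma}{s} \, \varphi'(r_\gamma/s).
\]
Now set
\[
I(s) = \sum_{\gamma \in \Gamma} \int \varphi(r_\gamma/s) \, d\|\hat T\| = \int \varphi \left( \frac{|y-u|}{s} \right) d\mu_T(y).
\]
Inequality~\eqref{eq:var} implies $k I(s) - s I'(s) \leq s I(s)$. In other words, the function $e^s s^{-k} I(s)$ is nondecreasing on $(0,\eta]$. Since $I(s) \geq v_T(u,s/2)$, its limit at~$0$ is at least $2^{-k} \kappa_k$. Since $I(\eta) \leq V_T(u,\eta)$, we obtain~\eqref{eq:mono}.
\end{proof}

\section{Filling of cycles lying near one orbit} \label{sec:orbit}

We now derive the estimate which takes the place of the cone inequality. In this section and the next one, $L$ is a separable Banach space on which a countable group~$\Gamma$ acts properly by affine isometries.

\begin{proposition} \label{prop:cone}
For every $n \geq 1$, there are positive constants $\varepsilon_n$ and~$B_n$ with the following property. Let $P$ be an $n$-cycle in~$L/\Gamma$ supported in $B(\bar x,r)$. Assume that
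\begin{equation} \label{eq:round}
N(x,9r) \leq 28^n N(x,2r) \quad \text{and} \quad N(x,9r) \, \M(P) \leq \varepsilon_n r^n.
\end{equation}
Then $P$ bounds an integral current supported in $B(\bar x,9r)$, of mass at most $B_n r \, \M(P)$.
\end{proposition}

After rescaling the norm, we may take $r=1$. Put $D=28^n$ and
\[
\Sigma = \{ \gamma \in \Gamma \mid |\gamma x-x| \leq 2 \}, \qquad N = \card \Sigma,
\]
so that $N(x,9) \leq DN$. The letter~$C$ will stand for constants depending only on~$n$. We first construct a map into~$\ell^2(\Gamma)$ and a map in the opposite direction.

Define $\Phi: \Gamma B(x,1) \longrightarrow \ell^2(\Gamma)$ by
\[
\Phi(z)(\gamma) = N^{-1/2} \, (6-|z-\gamma x|)_+.
\]
This map is equivariant, and each vector $\Phi(z)$ has at most $N(x,7) \leq DN$ nonzero coordinates. Hence $\Phi$ is $\sqrt{2D}$-Lipschitz and $|\Phi| \leq 6\sqrt D$. Looking at the coordinates in~$\Sigma$ when $z \in B(x,1)$, we also see that $|\Phi| \geq 1$.

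Let $O_z$ be the open ball of radius~$\frac14$ around~$\Phi(z)$, and let $O$ be the union of the balls~$O_z$ for $z \in \Gamma B(x,1)$.

\begin{lemma} \label{lem:beta}
There is an equivariant map $\beta:O \longrightarrow L$ such that, for every $z \in B(x,1)$, the restriction of~$\beta$ to~$O_z$ is $72D$-Lipschitz with values in $B(x,9)$. Furthermore,
\begin{equation} \label{eq:mult}
\card \{ \gamma \in \Gamma \mid \gamma y \in O_z \} \leq N(x,9) \quad \text{for every } y \in \ell^2(\Gamma).
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi \in \ell^2(\Gamma)$ be the unit vector equal to $N^{-1/2}$ on~$\Sigma$ and to zero elsewhere. The functions
\[
w_\gamma(y) = \big( \langle y,\gamma \xi \rangle - \tfrac12 \big)_+
\]
are $1$-Lipschitz and satisfy $w_{\gamma' \gamma}(\gamma' y) = w_\gamma(y)$.

Let $z \in B(x,1)$. If $\gamma$ and~$\sigma$ lie in~$\Sigma$, then $|z-\gamma \sigma x| \leq 5$. Thus, $\langle \Phi(z),\gamma \xi \rangle \geq 1$ for $\gamma \in \Sigma$. If $|\gamma x-x|>9$ and $\sigma \in \Sigma$, then $|z-\gamma \sigma x|>6$. Thus, $\langle \Phi(z),\gamma \xi \rangle = 0$ for such~$\gamma$. It follows that, on~$O_z$,
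\begin{equation} \label{eq:w}
w_\gamma \geq \tfrac14 \ \text{ if } \gamma \in \Sigma, \qquad w_\gamma = 0 \ \text{ if } |\gamma x-x|>9.
\end{equation}
We can therefore define an equivariant map on~$O$ by the convex combination
\[
\beta(y) = \frac{\sum_\gamma w_\gamma(y) \, \gamma x}{\sum_\gamma w_\gamma(y)}.
\]
It sends $O_z$ into $B(x,9)$. For $y,y' \in O_z$, we have
\[
\beta(y)-\beta(y') = \frac{\sum_\gamma \big( w_\gamma(y)-w_\gamma(y') \big) \big( \gamma x - \beta(y') \big)}{\sum_\gamma w_\gamma(y)}.
\]
By~\eqref{eq:w}, the numerator has norm at most $18 DN |y-y'|$ and the denominator is at least~$N/4$. This gives the Lipschitz bound.

In~\eqref{eq:mult}, we may assume that $y \in O_z$. If $\gamma y$ also lies in~$O_z$, then $w_\gamma(\gamma y) = w_1(y) \geq \frac14$. So $|\gamma x-x| \leq 9$ by~\eqref{eq:w}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
Let $Q$ be the space of Section~\ref{sec:hilb} with $b=6\sqrt D+1$. Property~(C4), applied to the homotopy $(t,z) \mapsto t \, \Phi(z)$, provides an integral current~$T_0$ in~$Q$ with $\partial T_0 = \Phi_\# P$ and $\M(T_0) \leq C \M(P)$. Let $T$ be the current given by Proposition~\ref{prop:mono}, with $k=n+1$.

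Denote by~$\delta$ the distance in~$\ell^2(\Gamma)$ to the image of~$\Phi$. This function descends to~$Q$ and vanishes on $\supp \partial T$. We claim that, if $\varepsilon_n$ is small enough,
\begin{equation} \label{eq:shell}
\|T\| \big( \{ \tfrac1{16} < \delta < \tfrac18 \} \big) = 0.
\end{equation}
Otherwise, this set contains a point~$\bar u$ to which Proposition~\ref{prop:mono} applies. We can choose its lift so that $|u-\Phi(z)|<\frac18$ for some $z \in B(x,1)$. Then $\frac78 \leq |u| \leq b-\frac78$, so the radius $\eta=\frac1{16}$ is admissible. Also, $B(u,\eta) \subset O_z$. From~\eqref{eq:mono}, \eqref{eq:lift}, \eqref{eq:mult} and~\eqref{eq:round}, we get
\[
2^{-k} \kappa_k \, e^{-\eta} \eta^k \leq \mu_T(O_z) \leq N(x,9) \, \M(T) \leq C \varepsilon_n.
\]
We fix $\varepsilon_n$ so small that this is impossible, which proves~\eqref{eq:shell}.

By~(C3) and~\eqref{eq:shell}, there is $s \in (\frac1{16},\frac18)$ such that $T' = T \llcorner \{\delta \leq s\}$ is integral and $\partial T' = \Phi_\# P$.

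Two points of $\{\delta<\frac18\} \subset \ell^2(\Gamma)$ at distance less than~$\frac18$ lie in a common ball~$O_z$. By Lemmas~\ref{lem:beta} and~\ref{lem:lip}, the map~$\beta$ induces a $C$-Lipschitz map from $\{\delta<\frac18\} \subset Q$ to $B(\bar x,9)$. Hence $\beta_\# T'$ is a filling of $(\beta \circ \Phi)_\# P$ in $B(\bar x,9)$, of mass at most $C \M(P)$.

It remains to join this cycle to~$P$. The homotopy
\[
h_t(z) = (1-t) \, \beta(\Phi(z)) + t z
\]
is equivariant on $\Gamma B(x,1)$. It sends $B(x,1)$ into $B(x,9)$ and is $10$-Lipschitz in~$t$. If $|z-z'|<1/(4\sqrt{2D})$, then $\Phi(z') \in O_z$, and so $|h_t(z)-h_t(z')| \leq C|z-z'|$. By Lemma~\ref{lem:lip}, each~$h_t$ induces a $C$-Lipschitz map on $B(\bar x,1)$. By~(C4), the current
\[
\beta_\# T' + h_\#([0,1] \times P)
\]
has boundary~$P$, support in $B(\bar x,9)$ and mass at most $C \M(P)$.
\end{proof}

\section{An equivariant isoperimetric inequality} \label{sec:iso}

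With Proposition~\ref{prop:cone} at hand, we can fill every cycle whose lifted volume is small at some scale. The precise statement is as follows.

\begin{theorem} \label{theo:iso}
For every $n \geq 0$, there is a constant $A_n \geq 1$, independent of $L$ and~$\Gamma$, with the following property. Let $Z$ be an $n$-cycle in~$L/\Gamma$ and let $\rho>0$. Assume that
\[
V_Z(x,A_n \rho) < \rho^n \quad \text{for every } x \in L.
\]
Then $Z$ bounds an integral current of mass at most $A_n \rho \, \M(Z)$, supported in the closed $A_n \rho$-neighborhood of $\supp Z$.
\end{theorem}

We argue by induction on~$n$. For $n=0$, the assumption forces $Z=0$, and we take $A_0=1$. From now on, $n \geq 1$ and the theorem is assumed in dimension~$n-1$.

The next lemma is an equivariant version of the decomposition in~\cite[\S3]{wen}, from which we borrow the choice of the radii. Its last assertion allows it to be iterated.

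\begin{lemma} \label{lem:step}
There are constants $K \geq 1$ and $\lambda \in (0,1)$, depending only on~$n$, with the following property. Let $Z$ be an $n$-cycle in~$L/\Gamma$ such that $V_Z(x,R) \leq \rho^n$ for every $x \in L$, where $R \geq K\rho$. Then $Z = Z'+\partial W$, where $Z'$ and~$W$ are integral currents such that
\begin{enumerate}
\item $Z'$ and $W$ are supported in the closed $K\rho$-neighborhood of $\supp Z$;
\item $\M(W) \leq K \rho \, \M(Z)$ and $\M(Z') \leq \lambda^n \M(Z)$;
\item $V_{Z'}(x,R-K\rho) \leq (\lambda \rho)^n$ for every $x \in L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $c=\frac12 12^{-n}$ and $\alpha = c/A_{n-1}$. Choose $\theta>0$ so that
\begin{equation} \label{eq:theta}
\theta<\kappa_n, \qquad 8^n \theta < \alpha^{n-1}, \qquad 2 \cdot 29^n \theta \leq \varepsilon_n.
\end{equation}
Define
\[
\lambda = (1+c)^{-1/n}, \qquad K = \max \big( 1, (40+6B_n) \, \theta^{-1/n} \big), \qquad r_0 = \theta^{-1/n} \rho.
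\]
In particular, $R \geq K\rho \geq 40 r_0$. We write $V$ and~$v$ for $V_Z$ and~$v_Z$. \\

\emph{Choice of the balls.}
Let $\bar x$ be a point at which $Z$ satisfies the density bound~(C2). Then $V(x,r) \geq v(x,r) \geq \theta r^n$ for small~$r$. On the other hand, $V(x,r) \leq \rho^n < \theta r^n$ for $r_0<r \leq R$. As $V(x,\cdot)$ is nondecreasing, there is a largest $r \leq R$ such that $V(x,r) \geq \theta r^n$. This radius $r=r(\bar x)$ lies in $(0,r_0]$. By~\eqref{eq:Vv}, it satisfies
\begin{equation} \label{eq:lower}
\theta r^n \leq N(x,2r) \, v(x,r)
\end{equation}
and
\begin{equation} \label{eq:upper}
N(x,sr) \, v(x,tr) \leq (s+t)^n \, \theta r^n \quad \text{for } s,t \geq 1 \text{ with } s+t \leq 40.
\end{equation}
Comparing~\eqref{eq:lower} with~\eqref{eq:upper} for $(s,t)=(2,10)$ and $(s,t)=(27,1)$, we find
\begin{equation} \label{eq:doubling}
v(x,10r) \leq 12^n v(x,r), \qquad N(x,27r) \leq 28^n N(x,2r).
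\end{equation}

By the Vitali covering lemma, we can select such points $\bar x_i \in \supp Z$, with radii $r_i=r(\bar x_i)$, so that the balls $B(\bar x_i,2r_i)$ are disjoint and the balls $B(\bar x_i,10r_i)$ cover $\|Z\|$-almost all of~$L/\Gamma$. The numbers $m_i = v(x_i,r_i)$ are positive, so the family is at most countable. \\

\emph{Cutting and filling.}
By~(C3), there is $t_i \in (r_i,2r_i)$ such that $Z_i = Z \llcorner B(\bar x_i,t_i)$ is integral and
\[
\M(\partial Z_i) \leq \frac{v(x_i,2r_i)}{r_i} \leq \frac{12^n m_i}{r_i}.
\]
The cycle $\partial Z_i$ is supported in $B(\bar x_i,2r_i)$. For every $x' \in L$, inequalities~\eqref{eq:count}, \eqref{eq:upper} and~\eqref{eq:theta} give
\[
V_{\partial Z_i}(x',r_i) \leq N(x_i,6r_i) \, \frac{v(x_i,2r_i)}{r_i} \leq 8^n \theta r_i^{n-1} < (\alpha r_i)^{n-1}.
\]
Since $A_{n-1} \alpha r_i = c r_i \leq r_i$, we can apply Theorem~\ref{theo:iso} in dimension~$n-1$ with the parameter~$\alpha r_i$. We obtain an integral current~$F_i$ supported in $B(\bar x_i,3r_i)$ with
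\begin{equation} \label{eq:F}
\partial F_i = \partial Z_i, \qquad \M(F_i) \leq c r_i \, \M(\partial Z_i) \leq \tfrac12 m_i.
\end{equation}

The cycle $P_i=Z_i-F_i$ is supported in $B(\bar x_i,3r_i)$ and has mass at most $2v(x_i,2r_i)$. It satisfies the assumptions~\eqref{eq:round} for the radius~$3r_i$. Indeed, the first one follows from~\eqref{eq:doubling}, and~\eqref{eq:upper} gives
\[
N(x_i,27r_i) \, \M(P_i) \leq 2 \cdot 29^n \theta r_i^n \leq \varepsilon_n (3r_i)^n.
\]
By Proposition~\ref{prop:cone}, $P_i=\partial W_i$, where $W_i$ is supported in $B(\bar x_i,27r_i)$ and $\M(W_i) \leq 6 B_n r_0 \, v(x_i,2r_i)$.

The balls $B(\bar x_i,2r_i)$ are disjoint, so the series
\[
W = \sum_i W_i, \qquad Z' = \Big( Z - \sum_i Z_i \Big) + \sum_i F_i
\]
converge in mass. We have $Z=Z'+\partial W$, and both currents are integral by~(C1). Assertion~(1) and the bound on~$\M(W)$ follow from the choice of~$K$. Next, $\M(Z_i) \geq m_i$, and $\M(Z) \leq 12^n \sum_i m_i$ by~\eqref{eq:doubling}. Together with~\eqref{eq:F}, this yields
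\[
\M(Z') \leq \M(Z) - \tfrac12 \sum_i m_i \leq (1-c) \, \M(Z) \leq \lambda^n \M(Z),
\]
which completes the proof of~(2). \\

\emph{Decay of the lifted volume.}
Fix $x \in L$ and put $a=10r_0$. For $0 \leq s \leq R-2a$, let
\[
G(s) = \sum_i m_i \, N(x_i,x,s+a).
\]
We apply~\eqref{eq:count} to three measures carried by $B(\bar x_i,a)$, namely $\|Z_i\|$, $\|F_i\|$ and the restriction of~$\|Z\|$ to $B(\bar x_i,10r_i)$. Summing over~$i$, we get
\[
\sum_i V_{Z_i}(x,s+2a) \geq G(s), \qquad \sum_i V_{F_i}(x,s) \leq \tfrac12 G(s), \qquad V(x,s) \leq 12^n G(s).
\]
The first inequality shows that $G(s)$ is finite. The mass measure of $Z-\sum_i Z_i$ is $\|Z\|-\sum_i \|Z_i\|$. Its lift gives to $B(x,s+2a)$, and hence to $B(x,s)$, a mass at most $V(x,s+2a)-G(s)$. Therefore,
\begin{equation} \label{eq:decay}
V_{Z'}(x,s) \leq V(x,s+2a) - \tfrac12 G(s) \leq V(x,s+2a) - c \, V(x,s).
\end{equation}

Let $V'=V_{Z'}(x,R-4a)$. Inequality~\eqref{eq:decay} with $s=R-4a$ shows that $V' \leq V(x,R-2a)$. With $s=R-2a$, it then gives
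\[
V' \leq V_{Z'}(x,R-2a) \leq \rho^n - c \, V'.
\]
So $V' \leq (\lambda \rho)^n$. Since $4a \leq K\rho$, assertion~(3) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:iso}]
Let $A_n=K/(1-\lambda)$ and $\rho_j=\lambda^j \rho$. Note that $A_n \rho_j - K \rho_j = A_n \rho_{j+1}$. Starting from $Z^{(0)}=Z$, we can thus apply Lemma~\ref{lem:step} repeatedly, with the parameters $\rho_j$ and $R=A_n \rho_j$ at the $j$-th step. This gives decompositions $Z^{(j)} = Z^{(j+1)} + \partial W^{(j)}$ with
\[
\M(Z^{(j)}) \leq \lambda^{nj} \M(Z), \qquad \M(W^{(j)}) \leq K \rho_j \, \M(Z).
\]
We have $\sum_j K \rho_j = A_n \rho$. Hence the series $W=\sum_j W^{(j)}$ converges in mass, and its sum has the required mass and support. Since $Z^{(j)}$ tends to zero, $\partial W=Z$. In particular, $W$ is integral.
\end{proof}

\section{Volume of balls in regular coverings} \label{sec:cover}

In this last section, we apply Theorem~\ref{theo:iso} to the fundamental cycle of a manifold and deduce the results of the introduction. \\

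Let $\hat M \longrightarrow M$ be a connected regular Riemannian covering of a closed manifold, with deck group~$\Gamma$, and let $R>0$. Denote by $V(\hat M,R)$ the largest volume of a ball of radius~$R$ in~$\hat M$. Let $\Lambda \subset \hat M$ be the preimage of a finite $\frac{R}{12}$-dense subset of~$M$.

The Rips complex~$\mathcal P_R$ has as simplices the finite subsets of~$\Lambda$ of diameter less than~$R$. The group~$\Gamma$ acts on it with finite stabilizers. After subdivision, $\mathcal P_R/\Gamma$ is a finite simplicial complex. Dividing the functions
\begin{equation} \label{eq:pou}
z \longmapsto \big( \tfrac R2 - d(z,x) \big)_+, \qquad x \in \Lambda,
\end{equation}
by their sum, we obtain the barycentric coordinates of an equivariant map $f:\hat M \longrightarrow \mathcal P_R$.

\begin{theorem} \label{theo:rips}
Assume that $M$ is oriented, of dimension $n \geq 1$, and that
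\[
V(\hat M,R) < (3A_n)^{-n} R^n.
\]
Then $f_*[M]=0$ in $H_n(\mathcal P_R/\Gamma;\Z)$.
\end{theorem}

\begin{remark}
The complex~$\mathcal P_R$ maps equivariantly to the classifying space for proper actions~$\underline{E}\Gamma$. Under the assumption of Theorem~\ref{theo:rips}, the class of~$M$ therefore vanishes in $H_n(\underline{E}\Gamma/\Gamma;\Z)$, whatever the torsion of~$\Gamma$. As $H_n(\underline{E}\Gamma/\Gamma;\Q) \simeq H_n(\Gamma;\Q)$, this refines the third case of Theorem~\ref{theo:known}.
\end{remark}

Before the proofs, we give two examples. The first one falls under Theorem~\ref{theo:tf} but is neither aspherical nor rationally essential.

\begin{example} \label{ex:klein}
Let $G$ be the fundamental group of the Klein bottle and let $\pi=G \times \Z^{n-1}$, with $n \geq 4$. This group is torsion-free. If $a$ is the element of order two in $H_1(G;\Z)$, then $h=a \times [\T^{n-1}]$ has order two in $H_n(\pi;\Z)$ and is represented by a map from~$\T^n$. Surgeries in dimensions $0$ and~$1$ turn this torus into a closed oriented manifold~$M$ with fundamental group~$\pi$ which still represents~$h$.

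The class of the double cover of~$M$ with group~$\Z^{n+1}$ is the transfer of~$h$. It is zero, because $H_n(\Z^{n+1};\Z)$ has no torsion. By~\cite{bab}, the classifying map of this cover deforms into the $(n-1)$-skeleton. Hence $\tilde M$ has finite Urysohn width of codimension one for every metric on~$M$, and the width inequalities say nothing for large~$R$. Nevertheless, \eqref{eq:main} holds for all metrics and all radii.
\end{example}

The second one shows that the range of radii in Theorem~\ref{theo:tau} is the right one.

\begin{example}
Let $M=\R P^2 \times \T^{n-2}$, with the product of the round metric of curvature~$1$ and a flat metric. Then $M$ is essential and $\tau(M,g)$ is the diameter of the unit sphere. Since $V(\tilde M,R) \leq C_n R^{n-2}$, the ratio $V(\tilde M,R)/R^n$ tends to zero as $R/\tau(M,g)$ tends to infinity. On the other hand, shrinking the torus makes the systole arbitrarily small when $n \geq 3$, without changing $\tau(M,g)$ or~$\tilde M$.
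\end{example}

\begin{proof}[Proof of Theorem~\ref{theo:rips}]
Identify each point $x \in \hat M$ with the function $d(x,\cdot)$ on~$\hat M$. This identification preserves distances for the supremum norm. Let $L$ be the closure, for this norm, of the affine hull of these functions. Once an origin is chosen, $L$ is a separable Banach space. The group~$\Gamma$ acts on it by affine isometries extending the deck transformations. The action is proper, because it is proper on~$\hat M$.

Let $Z$ be the cycle of integration over $M \subset L/\Gamma$. Its lifted measure is the Riemannian measure of~$\hat M$. The intersection of~$\hat M$ with a ball of radius~$R/3$ in~$L$ is contained in a ball of radius~$R$ in~$\hat M$. With $\rho=R/(3A_n)$, we thus have $V_Z(x,A_n\rho)<\rho^n$ for every $x \in L$. By Theorem~\ref{theo:iso}, $Z$ bounds an integral current~$W$ supported in~$L'/\Gamma$, where $L'$ is the closed $\frac R3$-neighborhood of~$\hat M$ in~$L$.

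The functions~\eqref{eq:pou} make sense on~$L$. At each point of~$L'$, one of them is at least~$R/12$, and the vertices for which they are positive span a simplex of~$\mathcal P_R$. So $f$ extends to an equivariant map $L' \longrightarrow \mathcal P_R$. Embed the polyhedron $\mathcal P_R/\Gamma$ piecewise linearly in a Euclidean space. The induced map $f:L'/\Gamma \longrightarrow \mathcal P_R/\Gamma$ is then Lipschitz. Indeed, any two points of~$L'/\Gamma$ have lifts realizing their distance in a fixed bounded subset of~$L'$, and only finitely many of the functions~\eqref{eq:pou} are nonzero on this subset.

Thus, $f_\# Z$ bounds the integral current~$f_\# W$ in the compact polyhedron~$\mathcal P_R/\Gamma$. Compactly supported integral currents in a Euclidean space are those of H.~Federer and W.~Fleming (see~\cite[\S11]{a-k}), and they compute the integral homology of compact polyhedra (see~\cite[\S5]{f-f}). We conclude that $f_*[M]=0$.
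\end{proof}

\begin{proof}[Proof of Theorems~\ref{theo:tf} and~\ref{theo:tau}]
Theorem~\ref{theo:tf} is the case $\tau(M,g)=\infty$ of Theorem~\ref{theo:tau}. Let $\Gamma=\pi_1(M)$ and $R \leq \tau(M,g)$.

Suppose first that $M$ is orientable, and take $\hat M=\tilde M$. An element of~$\Gamma$ fixing a point of~$\mathcal P_R$ preserves a simplex. It then has an orbit of diameter less than~$R$ in~$\tilde M$, so it is trivial. Hence $\mathcal P_R \longrightarrow \mathcal P_R/\Gamma$ is a principal $\Gamma$-bundle, whose pullback by~$f$ is $\tilde M \longrightarrow M$. The classifying map of~$M$ therefore factors through~$f$ up to homotopy. Since $M$ is essential, $f_*[M] \neq 0$, and Theorem~\ref{theo:rips} gives
\[
V(\tilde M,R) \geq (3A_n)^{-n} R^n.
\]

Suppose now that $M$ is nonorientable, with orientation character $w:\Gamma \longrightarrow \{\pm 1\}$. The group $\Gamma'=\Z \rtimes_w \Gamma$ acts on the Riemannian product $\tilde M \times \R$ by
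\[
(m,\gamma) \cdot (x,t) = (\gamma x, w(\gamma) t+m).
\]
This action is free and preserves the orientation. The quotient~$M'$ is a closed orientable circle bundle over~$M$, with fundamental group~$\Gamma'$.

Choose a class in $H^n(\Gamma;\Z_2)$ which is nonzero on~$[M]$. Its pullback to~$M'$ is Poincar\'e dual to a fiber. The class in $H^1(\Gamma';\Z_2)$ given by $(m,\gamma) \mapsto m \bmod 2$ is nonzero on the fiber. The product of these two classes is therefore nonzero on~$[M']$, and $M'$ is essential.

If $\gamma \neq 1$, an orbit of $(m,\gamma)$ projects onto an orbit of~$\gamma$. If $m \neq 0$, the orbits of $(m,1)$ are unbounded. Hence $\tau(M') \geq \tau(M,g)$, and the orientable case yields
\[
2R \, V(\tilde M,R) \geq V(\tilde M \times \R,R) \geq (3A_{n+1})^{-n-1} R^{n+1}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:loops}]
Define $R$ by $c_n R^n = (k+1) \vol(M,g)$. By Theorem~\ref{theo:tf}, some ball of radius~$R$ in~$\tilde M$ has volume at least $(k+1) \vol(M,g)$. This ball contains $k+1$ lifts of some point of~$M$. Joining one of them to the others by minimizing geodesics gives the required loops, of length at most~$2R$.
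\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sphere}]
The quotient~$M$ is homotopy equivalent to a lens space or to a real projective space, so it is essential. Every nontrivial element generates~$\Z_p$. Thus, $\tau(M,g)$ is the least diameter of an orbit. Theorem~\ref{theo:tau} with $R=\tau(M,g)$ gives $c_n \tau(M,g)^n \leq \vol(S^n,g)$.
\end{proof}

\end{document}
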